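\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{remark}[definition]{Remark}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tV}{\widetilde{\mathcal{V}}}
\newcommand{\nk}{\mathfrak{n}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\Real}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
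\renewcommand{\ge}{\geqslant}

\title[Breakdown of capillary jets]{Breakdown of Capillary Jets below the Energy of the Cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A cylindrical jet is unstable under perturbations longer than its circumference, and is expected to break. We consider periodic axisymmetric jets of ideal fluid whose period is less than a threshold lying strictly beyond this Plateau limit. We prove that \emph{every} solution with less energy than the cylinder of the same volume has finite lifespan. For periods between the Plateau limit and the threshold, every linearly growing perturbation of small size $\epsilon$ breaks down before time $\omega^{-1}\log(1/\epsilon)+O(1)$, where $\omega$ is Rayleigh's growth rate. A non-sharp energy criterion holds for all periods. If the surface is allowed to overturn, the energy criteria still exclude global regular solutions, unless a ring of fluid detaches in infinite time.
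\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{History of the problem}

Plateau \cite{Pl} found that a liquid cylinder of radius $R$ can lower its area, at fixed volume, by deformations of wavelength $L>2\pi R$. For an ideal fluid of unit density and surface tension $\sigma$, Rayleigh \cite{Ra} computed the growth rate $\omega$ of these deformations,
\begin{equation}\label{eq:omega}
\omega^2=\sigma k\left(\frac1{R^2}-k^2\right)\frac{I_1(kR)}{I_0(kR)},\qquad k=\frac{2\pi}{L},
\end{equation}
where $I_0,I_1$ are the modified Bessel functions. In experiments the growth does not saturate. The jet breaks, after a time which is logarithmic in the size of the disturbance \cite{EV}. Numerical computations indicate that the surface overturns shortly before the neck closes \cite{DHL}.

The Cauchy problem was solved locally in time by Huang-Karakhanyan \cite{HK} for axisymmetric jets, and by Yang \cite{Y1} without symmetry. Recently, Shao-Yang \cite{SY} constructed the stable and unstable manifolds of the cylinder. They also showed that periodic solutions starting outside a narrow cone leave a fixed small neighborhood of it. These works do not describe what happens afterwards. In particular, they leave open whether the instability may saturate into a smooth motion defined for all time.

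For other free boundary Euler flows, breakdown has been obtained by constructing solutions near a prescribed final configuration. This is the case for overturning \cite{CCFGL}, for splash singularities \cite{CCFGG,CS}, and for the collapse of a cavity \cite{LY}. A different approach, going back to Levine \cite{Le}, Glassey \cite{Gl} and Sideris \cite{Si}, uses virial identities and applies to all data satisfying an inequality. Integral identities for water waves are classical \cite{BO,LH}. Alazard-Zuily \cite{AZ} proved an exact virial theorem over a flat bottom and deduced lower bounds on the growth of the slope in the Rayleigh-Taylor instability; see \cite{Y2} for two fluids. In this paper we show that, for jets, a virial identity bounds the lifespan itself.

\subsection{Setting of the problem}

\subsubsection{Periodic axisymmetric jets}
Let $(r,z)$ be the meridian coordinates, with $z\in\T_L:=\R/L\Z$. A \emph{profile} is an embedded, closed, non-contractible $C^2$ curve $\Gamma$ in $]0,+\infty[\times\T_L$. It need not be a graph. We denote by $D$ the open region between the axis and $\Gamma$. By rotation, $D$ and $\Gamma$ generate the fluid domain $\Omega$, which contains the axis, and its free surface $\Sigma$. The velocity is $u=\nabla\phi$, where $\phi=\phi(t,r,z)$ is $L$-periodic in $z$, and
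\begin{equation}\label{eq:euler}
\left\{\begin{array}{ll}
\Delta\phi=0,\quad \partial_t\phi+\frac12|u|^2+P=0, & \text{in }\Omega(t),\\[0.5ex]
P=\sigma\kappa, & \text{on }\Sigma(t),\\[0.5ex]
\Sigma(t)\text{ is transported by }u. &
\end{array}\right.
\end{equation}
Here $\kappa$ is the sum of the principal curvatures, so that $\sigma$ is half the constant used in \cite{Y1}. We call a solution \emph{regular} if
\begin{itemize}
\item $\Gamma(t)$ is a profile depending continuously on $t$ in $C^2$;
\item $\phi,\partial_t\phi,\nabla\phi,\nabla^2\phi$ are continuous up to the boundary;
\item $\|P(t)\|_{H^1(\Omega(t))}$ is locally bounded in time.
\end{itemize}
Regular solutions conserve the volume $|\Omega|=:\pi R^2L$, which defines the mean radius $R$, and the energy
\[
E=\frac12\int_{\Omega}|u|^2+\sigma|\Sigma| .
\]
The cylinder at rest with the same volume has energy $E_c:=2\pi\sigma RL$.

\subsubsection{Overhangs}
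An overturned surface may carry a ring of fluid joined to the rest by a very narrow passage. We measure this by a Cheeger constant. Let $\widetilde D$ be the image of $D$ under the map $(r,z)\mapsto(r^2/R^2,z/R)$, which turns volume into area.

\begin{definition}
The \emph{neck parameter} $\nk$ of a profile is the largest number in $[0,1]$ such that
\[
\nk\,|U|\le \operatorname{length}(\widetilde D\cap\partial U)
\]
for every open set $U\subset\widetilde D$ at positive distance from the axis.
\end{definition}

Thus $\nk$ is small only if some ring can be separated from the axis by a cut which is short compared with its volume. If $\Gamma$ is a graph over the axis, then $\nk$ is bounded from below in terms of the area, however thin or steep the jet is (Lemma \ref{lem:cheeger}). When $\int^{+\infty}\nk(t)^2dt<+\infty$, we say that \emph{a ring detaches in infinite time}.

\subsection{Craig-Sulem-Zakharov formulation}

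Suppose that $\Gamma(t)=\{r=\eta(t,z)\}$ and let $\psi$ be the trace of $\phi$. With $G(\eta)\psi=(\phi_r-\eta_z\phi_z)|_{r=\eta}$, the problem \eqref{eq:euler} becomes
\begin{equation}\label{eq:WW}
\left\{\begin{aligned}
&\eta_t=G(\eta)\psi,\\
&\psi_t+\frac{\psi_z^2}2-\frac{(G(\eta)\psi+\eta_z\psi_z)^2}{2(1+\eta_z^2)}+\sigma\kappa=0 .
\end{aligned}\right.
\end{equation}
Fix $p>3$. By \cite[Theorem 1.1]{Y1}, all data in $H^{p+\frac12}(\T_L)\times H^p(\T_L)$ with $\eta>0$ generate a unique maximal solution of \eqref{eq:WW}, continuous in this space and with $\eta>0$. Axisymmetry is preserved because of uniqueness. We denote the interval of existence by $]T_-,T_+[$. By elliptic regularity, $\phi\in H^{p+\frac12}(\Omega)$ and $\partial_t\phi\in H^{p-1}(\Omega)$, so these solutions are regular.

\subsection{Main results}

Our first theorem identifies the energy of the cylinder as a threshold for breakdown.

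\begin{theorem}\label{thm:main}
There is a universal constant $\Lambda>2\pi$ such that the following holds whenever $L<\Lambda R$.

(1) If $E<E_c$, the solution of \eqref{eq:WW} has finite lifespan in both directions of time. More generally, every regular solution of \eqref{eq:euler} with $E<E_c$, defined on an interval $J$, satisfies
\begin{equation}\label{eq:main}
\int_J\nk(t)^2dt\le C(E_c-E)^{-\frac12},
\end{equation}
where $C$ depends only on $\sigma,R,L$.

(2) The cylinder at rest is the only solution of \eqref{eq:WW} with $E=E_c$ which exists for all $t\in\R$.
\end{theorem}

The threshold is sharp, since the cylinder is a global solution. For $2\pi R<L<\Lambda R$, the condition $E<E_c$ defines an open set of data whose closure contains the cylinder. By \eqref{eq:main}, continuing such a solution past overturning does not restore global existence: either it stops being regular in finite time, or a ring detaches in infinite time. By (2), every nontrivial orbit on the unstable manifold of \cite{SY} has $T_+<+\infty$ for these periods.

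The second theorem concerns small perturbations, with no sign condition on $E-E_c$. For $2\pi R<L$ and $k=2\pi/L$, set
\[
\cU(\eta_1,\psi_1):=\int_{\T_L}\left(\omega\eta_1+\frac{kI_1(kR)}{I_0(kR)}\psi_1\right)e^{ikz}dz .
\]
The first Fourier mode of the linearized solution with data $(\eta_1,\psi_1)$ grows like $e^{\omega t}$ exactly when $\cU\neq0$. This fails only on a closed subspace of codimension two.

\begin{theorem}\label{thm:small}
Let $2\pi R<L<\Lambda R$ and $M>0$. There exist $\epsilon_0,C>0$ with the following property. Suppose that
\[
\|\eta_1\|_{H^{p+\frac12}}+\|\psi_1\|_{H^p}\le M,\qquad|\cU(\eta_1,\psi_1)|\ge M^{-1},\qquad0<\epsilon\le\epsilon_0 .
\]
Then the solution of \eqref{eq:WW} with initial data $(R+\epsilon\eta_1,\epsilon\psi_1)$ satisfies
\[
T_+\le t_\epsilon+C,\qquad t_\epsilon:=\frac1\omega\log\frac1\epsilon .
\]
More generally, every regular solution of \eqref{eq:euler} with these data, defined on $[0,T[$ with $t_\epsilon<T\le1/\epsilon$, satisfies $\int_{t_\epsilon}^T\nk^2dt\le C$.
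\end{theorem}

For arbitrary periods we obtain a smaller threshold.

\begin{theorem}\label{thm:all}
Let $L>0$ be arbitrary and $E<E_c/\sqrt2$. Then the solution of \eqref{eq:WW} has finite lifespan in both directions of time. Every regular solution of \eqref{eq:euler} on an interval $J$ satisfies $\int_J\nk^2dt\le C(\sigma,R,L,E)$.
\end{theorem}

This applies, for example, to balls at rest joined by sufficiently thin threads when $L\ge13R$.

\begin{remark}
Some questions are not settled here. We do not determine whether the breakdown is a pinch-off, a self-contact or a loss of smoothness, and we do not exclude the detachment of a ring in infinite time. The constant $\Lambda$ given by the proof is close to $2\pi$, so the sharp threshold is not proved for long periods. Finally, open sets of data are always meant within the axisymmetric class.
\end{remark}

\subsection{Idea of the proof}

\subsubsection{Virial identity}
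Take $\sigma=R=1$. We consider $\cV=\int_\Gamma(r^2-1)\phi\,dz$ and prove that
\[
\cV'=\cD+\cK,
\]
where $\cD\ge0$ is quadratic in the velocity and $\cK$ depends only on the profile. This is a cylindrical counterpart of the identity of \cite{AZ}, with the axis in place of the bottom. The key observation is that $\nk^2\cV^2\le C\cD$, with a constant independent of the slope and of the thickness of the jet. Hence a positive lower bound on $\cK$ yields a Riccati inequality, as in the concavity method of \cite{Le,Gl}.

\subsubsection{A geometric inequality}
Conservation of energy controls only the area. We therefore need $\cK>0$ for every profile with less area than the cylinder, including rough and overturned ones. We prove this for $L\le2\pi$, by reducing it to a Wirtinger inequality with linear growth in the gradient. At $L=2\pi$ the inequality degenerates to fourth order at the cylinder, so the constants matter.

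\subsubsection{Beyond the Plateau limit}
For $L$ slightly larger than $2\pi$, the inequality may fail, but only near the cylinder. There we correct $\cV$ by a second virial quantity, attached to the unstable mode. Combining a virial argument with the hyperbolic dynamics near an equilibrium is an idea familiar from the work of Nakanishi-Schlag \cite{NS}. All our estimates are at the level of the energy, so no bound on higher derivatives is needed.

\subsection{Plan of the paper}
Section \ref{Sect:pre} collects elementary facts on profiles, and Section \ref{Sect:virial} contains the virial identities. The geometric inequality is proved in Section \ref{Sect:geom}, with a pointwise computation left to Appendix \ref{App}. Section \ref{Sect:local} treats profiles close to the cylinder. The main theorems are proved in Section \ref{Sect:proof}.

\subsection{Notations and conventions}
By rescaling space and time, we assume from now on that $\sigma=R=1$.

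- We parametrize $\Gamma$ by arclength $s\in\R/\ell\Z$, oriented so that $z$ increases by $L$ over one period. We set
\[
\tau=z_s,\qquad x=1-\tau\in[0,2],\qquad \zeta=r-1,\qquad d=\max_\Gamma|\zeta| .
\]
The outward normal is $n=\tau e_r-r_se_z$.

- The integral $\iint$ is over $D$ with respect to $dr\,dz$. The integral $\int\cdots ds$ is over $\Gamma$, and $\int\cdots dz$ is over $\T_L$.

- We write $a=\int r\,ds=|\Sigma|/2\pi$, $\cA=a-L$ and $\cA_\pm=\max(\pm\cA,0)$. The relative energy is
\begin{equation}\label{eq:en}
\en:=\frac{E-E_c}{2\pi}=\frac12\iint r|u|^2+\cA\ \ge\ \cA .
\end{equation}

- The cross-section of $\Omega$ at height $z$ has area $\pi m(z)$. We set $\mu=m-1$, so that $\int\mu\,dz=0$.

- The letters $c,C$ denote positive constants which may change from line to line. In Sections \ref{Sect:geom} and \ref{Sect:local} they are universal unless otherwise stated.

\section{Preliminaries}\label{Sect:pre}

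This section contains the facts on profiles that are used throughout the paper.

\subsection{Geometry of profiles}

Green's formula reads
\begin{equation}\label{eq:green}
\iint\partial_rf=\int f\tau\,ds-\int f(0,z)\,dz .
\end{equation}
Taking $f=1$ and $f=r^2$ gives $\int\tau\,ds=\int r^2\tau\,ds=L$. Consequently,
\begin{equation}\label{eq:area}
\cA=\int\left(r-\frac{1+r^2}2\tau\right)ds=\int\left(\frac{1+r^2}{2}\,x-\frac{\zeta^2}2\right)ds .
\end{equation}
From $r_s^2+\tau^2=1$ and $\kappa=\tau/r+r_s\tau_s-\tau r_{ss}$ we obtain
\begin{equation}\label{eq:curv}
2x=\zeta_s^2+x^2,\qquad \kappa\tau=\frac{\tau^2}r-r_{ss}.
\end{equation}
Since the mean radius is $1$, we have $\min r\le1\le\max r$. The curve covers its range of radii at least twice, so
\begin{equation}\label{eq:osc}
d\le\max r^2-\min r^2\le\int r|r_s|\,ds\le a,\qquad\max r^2\le1+a .
\end{equation}

\subsection{The neck parameter}

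\begin{lemma}\label{lem:cheeger}
If $f\in C^1(\overline D)$ vanishes on the axis, then
\begin{equation}\label{eq:cheeger}
\nk\iint2r|f|\le\iint\big(|f_r|+2r|f_z|\big).
\end{equation}
If $\Gamma$ is a graph over the axis, then $\nk\ge(1+a)^{-1}$.
\end{lemma}

\begin{proof}
Work in the variables $(r^2,z)$ and apply the definition of $\nk$ to $U=\{|f|>\lambda\}$. Integrating in $\lambda>0$ and using the co-area formula gives \eqref{eq:cheeger}.

For a graph, each point of an admissible set $U$ is joined to the axis by a segment $z=\text{const}$ lying in $\widetilde D$. This segment meets $\partial U$. The length of $\widetilde D\cap\partial U$ is therefore at least the measure of the projection of $U$ on the axis, which is at least $|U|/\max r^2$. We conclude by \eqref{eq:osc}.
\end{proof}

\section{Virial identities}\label{Sect:virial}

In this section we consider a regular solution of \eqref{eq:euler}. We write $D_t=\partial_t+u\cdot\nabla$ and use
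\[
\frac{d}{dt}\iint rf=\iint rD_tf,\qquad D_tu=-\nabla P,\qquad D_t\phi=\frac12|u|^2-P .
\]
Since $\phi$ and $\partial_t\phi$ are harmonic, all the fields are smooth in space near the axis, and so is $u_r/r$. We set $\phi_0(z)=\phi(0,z)$.

\subsection{The main identity}

\begin{proposition}\label{prop:virial}
The quantity $\cV:=\int(r^2-1)\phi\,\tau\,ds$ satisfies $\cV'=\cD+\cK$, where
\begin{align}
\cD&:=\iint\left[\Big(2r+\frac1r\Big)u_r^2+ru_z^2\right]+\frac12\int(\partial_z\phi_0)^2dz\ \ge\ \iint r|u|^2,\label{eq:D}\\
\cK&:=\int\left[\Big(r+\frac1r\Big)\tau^2-2r\right]ds .\label{eq:K}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{eq:green}, $\int r^2\phi\tau\,ds=\iint r(ru_r+2\phi)$. Moreover,
\[
rD_t(ru_r+2\phi)=r(u_r^2+|u|^2)-\partial_r(r^2P).
\]
By \eqref{eq:curv}, $\int r^2\kappa\tau\,ds=\int(r\tau^2+2rr_s^2)\,ds=\int r(2-\tau^2)\,ds$. Hence
\begin{equation}\label{eq:v2}
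\frac d{dt}\int r^2\phi\tau\,ds=\iint r(2u_r^2+u_z^2)-\int r(2-\tau^2)\,ds .
\end{equation}

Similarly, $\int\phi\tau\,ds=\iint u_r+\int\phi_0\,dz$. We have $rD_t(u_r/r)=-\partial_rP-u_r^2/r$, and $\int\kappa\tau\,ds=\int\tau^2r^{-1}ds$. Therefore
\[
\frac d{dt}\iint u_r=\int P(0,z)\,dz-\int\frac{\tau^2}r\,ds-\iint\frac{u_r^2}r .
\]
On the axis, Bernoulli's equation reads $\partial_t\phi_0=-P(0,z)-\frac12(\partial_z\phi_0)^2$. The pressure cancels in the sum, and
\begin{equation}\label{eq:v0}
\frac d{dt}\int\phi\tau\,ds=-\iint\frac{u_r^2}r-\frac12\int(\partial_z\phi_0)^2dz-\int\frac{\tau^2}r\,ds .
\end{equation}
It remains to subtract \eqref{eq:v0} from \eqref{eq:v2}.
\end{proof}

The kinetic term controls the virial quantity itself.

\begin{proposition}\label{prop:reverse}
We have $\nk|\cV|\le C\sqrt\cD$, where $C$ depends only on $L$ and on an upper bound for $a$.
\end{proposition}

\begin{proof}
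Let $f=\phi-\phi_0$, which vanishes on the axis. By \eqref{eq:green},
\[
\cV=\iint(r^2-1)u_r+\iint2rf+\int\mu\phi_0\,dz .
\]
Since $\int\mu\,dz=0$ and $\int|\mu|\,dz\le2L$, the last term is at most $2L\int|\partial_z\phi_0|\,dz$ in absolute value. We bound the first term using \eqref{eq:osc}, and the second using \eqref{eq:cheeger}. As $\nk\le1$, this gives
\[
\nk|\cV|\le C\left(\iint|u_r|+\iint r|u_z|+\int|\partial_z\phi_0|\,dz\right).
\]
Since $\iint r=L/2$, each term is at most $C\sqrt\cD$ by the Cauchy-Schwarz inequality.
\end{proof}

\subsection{The first Fourier mode}

Let $k=2\pi/L$ and consider the harmonic function $W=I_0(kr)e^{ikz}$. We associate with a profile the complex numbers
\[
N:=\iint rW,\qquad\cF:=\int r\,\nabla^2W(n,n)\,ds .
\]

\begin{proposition}\label{prop:mode}
We have
\begin{equation}\label{eq:mode}
N'=\iint r\,u\cdot\nabla W,\qquad N''=\iint r\,\nabla^2W(u,u)+\cF .
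\end{equation}
\end{proposition}

\begin{proof}
The first formula is the transport theorem. Differentiating it produces the first term of $N''$ and the term $-\frac1{2\pi}\int_\Omega\nabla P\cdot\nabla W$. Since $W$ is harmonic, the latter equals
\[
-\frac1{2\pi}\int_\Sigma\kappa\,\partial_nW=-\frac1{2\pi}\int_\Sigma\operatorname{div}_\Sigma\nabla W=\frac1{2\pi}\int_\Sigma\nabla^2W(n,n)=\cF.\qedhere
\]
\end{proof}

\section{A geometric inequality}\label{Sect:geom}

This section and the next one concern a single profile, and time plays no role. Our goal here is the following inequality. It shows in particular that, for $L\le2\pi$, every profile with $\cA\le0$ other than the cylinder has $\cK>0$.

\begin{proposition}\label{prop:geom}
If $L\le6.3$ and $\cA<0.01$, then
\begin{equation}\label{eq:geom}
\cK+6\cA\ge c\,d^4-C(L-2\pi)_+-C\cA_+ .
\end{equation}
\end{proposition}

We first express the left hand side through the cross-section $m$. We then apply a pointwise inequality and a form of Wirtinger's inequality.

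\subsection{Reduction to the cross-section}

The shear $(r,z)\mapsto(r,z+\lambda r)$ preserves $L$, $d$ and the volume, while $\cK$ and $\cA$ depend continuously on $\lambda$. By Sard's theorem, for almost every $\lambda$ the zeros of $\tau$ on the sheared curve are simple. We may therefore assume that $\tau$ has finitely many zeros. Then $m$ is positive and absolutely continuous.

For all but finitely many $z$, the curve crosses the level $z$ at radii $r_1<\dots<r_{2j+1}$. We have $m=\sum(-1)^{i+1}r_i^2\le r_{2j+1}^2$. Set
\[
F_i=\sqrt{r_i^2+(r_ir_i')^2},\qquad F=\sum_iF_i .
\]
The triangle inequality in $\R^2$ and a change of variable give
\begin{equation}\label{eq:F}
F\ge\sqrt{m+m'^2/4},\qquad a=\int F\,dz .
\end{equation}
Moreover,
\[
\int\Big(r+\frac1r\Big)\tau^2ds=\int\sum_i\frac{1+r_i^2}{F_i}\,dz\ge\int\frac{1+m}F\,dz ,
\]
by keeping only the outermost crossing. Since $\int m\,dz=L$, we obtain
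\begin{equation}\label{eq:J}
\cK+6\cA\ge\int\left(4F+\frac{1+m}F-4-2m\right)dz .
\end{equation}

\begin{lemma}\label{lem:max}
Under the hypotheses of Proposition \ref{prop:geom}, $\sqrt m\le12/5$.
\end{lemma}

\begin{proof}
Let $m_-\le1\le m_+$ be the extrema of $m$. By \eqref{eq:F} and Minkowski's inequality,
\[
a^2\ge\Big(\int\sqrt m\,dz\Big)^2+(m_+-m_-)^2 .
\]
The square root lies above its chord on $[m_-,m_+]$. Its mean is thus at least $(1+\sqrt{m_+m_-})/(\sqrt{m_+}+\sqrt{m_-})$, and so
\[
(m_+-m_-)^2\le a^2-L^2+L^2\,\frac{(m_+-1)(1-m_-)}{m_+}.
\]
Suppose that $m_+\ge5.76$. Then $m_+^2(1-m_-)\le(m_+-m_-)^2$ and $L^2(m_+-1)/m_+^3\le0.99$. It follows that $a^2-L^2\ge0.01\cdot4.76^2>0.2$. This contradicts $\cA<0.01$.
\end{proof}

\subsection{Proof of the inequality}

We introduce the nondecreasing Lipschitz function
\[
\Theta(\rho)=4(\rho-1)-2\log\rho\quad\text{for }\rho\ge\tfrac23,\qquad\Theta(\rho)=\Theta(\tfrac23)\quad\text{for }\rho\le\tfrac23 .
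\]
We denote its right derivative by $\Theta'$. Note that
\begin{equation}\label{eq:Theta}
-0.53<\Theta(2/3)<-0.52,\qquad\Theta(12/5)<3.85 .
\end{equation}
The following lemma is proved in Appendix \ref{App}.

\begin{lemma}\label{lem:point}
Let $0<\rho\le12/5$, $m=\rho^2$ and $\mu=m-1$. For all $F\ge\rho$ and all $y\ge0$ with $y^2\le24/5$,
\begin{multline}\label{eq:point}
4F+\frac{1+m}F-4-2m\\
\ge\frac14\left(2y\,\Theta'(\rho)\frac{\sqrt{F^2-m}}{\rho}-y^2-2\Theta(\rho)\mu+\mu^2\right)+c\mu^4 .
\end{multline}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:geom}]
Let $\theta(z)=\Theta(\sqrt{m(z)})$, and write its range as $[\theta_0-h,\theta_0+h]$. By Lemma \ref{lem:max} and \eqref{eq:Theta}, $h<2.19$, so $h^2<24/5$. By \eqref{eq:F},
\[
|\theta'|\le\Theta'(\sqrt m)\frac{\sqrt{F^2-m}}{\sqrt m}\quad\text{almost everywhere}.
\]
We apply Lemma \ref{lem:point} with $y=\sqrt{h^2-(\theta-\theta_0)^2}$. Together with \eqref{eq:J}, it gives
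\begin{equation}\label{eq:J2}
\cK+6\cA\ge\frac14\int\big(2y|\theta'|-y^2-2\theta\mu+\mu^2\big)dz+c\int\mu^4dz .
\end{equation}
The periodic function $\theta$ covers its range at least twice, so $\int y|\theta'|\,dz\ge\pi h^2$. Also $\int y^2dz=Lh^2-\int(\theta-\theta_0)^2dz$. Since $\int\mu\,dz=0$, the first integral in \eqref{eq:J2} is at least
\[
(2\pi-L)h^2+\int(\theta-\theta_0-\mu)^2dz .
\]
Therefore
\begin{equation}\label{eq:J3}
\cK+6\cA\ge c\int\mu^4dz-C(L-2\pi)_+ .
\end{equation}

It remains to recover $d$. By Minkowski's inequality and \eqref{eq:osc},
\[
a^2\ge\Big(\int r|\tau|\,ds\Big)^2+\Big(\int r|r_s|\,ds\Big)^2\ge\Big(\int\sqrt m\,dz\Big)^2+d^2 .
\]
As $\sqrt m\ge\frac12(1+m-\mu^2)$, we deduce that $d^2\le2a\big(\cA+\frac12\int\mu^2dz\big)$. Hence $d^4\le C\big(\cA_++\int\mu^4dz\big)$, and \eqref{eq:geom} follows from \eqref{eq:J3}.
\end{proof}

\section{Profiles beyond the Plateau limit}\label{Sect:local}

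We now suppose that $\delta:=L-2\pi>0$. The error term $C\delta$ in \eqref{eq:geom} matters only when $d$ is small. In that region it is compensated by the force acting on the unstable mode. The main result of this section is the following.

\begin{proposition}\label{prop:corr}
For every sufficiently small $\gamma>0$ there exist $\delta_0\in\,]0,0.01[$ and $c,C>0$, depending only on $\gamma$, such that
\begin{equation}\label{eq:corr}
\cK+\gamma\Real(\overline N\cF)\ge c\,\delta d^2+4\cA_--C\cA_+
\end{equation}
whenever $0<\delta\le\delta_0$ and $\cA\le\delta_0$.
\end{proposition}

In Sections \ref{subsect:decomp}--\ref{subsect:force} we write $\alpha=\cA_+$ and assume that
\begin{equation}\label{eq:small}
\delta,\ \alpha,\ d\le d_1 .
\end{equation}
Here $d_1<0.01$ is a universal constant, which will be decreased finitely many times. No assumption is made on the slope.

\subsection{Decomposition of the profile}\label{subsect:decomp}

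Let $\cT=\int x\,ds=\ell-L$ and $\nu=2\pi/\ell$. By \eqref{eq:area}, $\cT\le2\alpha+d^2\ell$. Hence $\ell\le7$ and
\begin{equation}\label{eq:T}
\cT\le C(d^2+\alpha),\qquad0\le1-\nu^2\le C(\delta+d^2+\alpha).
\end{equation}
We expand $\zeta$ in Fourier series with respect to \emph{arclength}. After translating $s$, we may write
\[
\zeta=w+b,\qquad w=\beta\cos\nu s,\qquad0\le\beta\le2d,
\]
where $b$ is orthogonal to $e^{\pm i\nu s}$ and $|b|\le3d$. Let $\bar b$ be the mean of $b$, and set $\cE=\|b\|_{H^1}^2+\int x^2ds$.

\begin{lemma}\label{lem:decomp}
Under \eqref{eq:small},
\[
\bar b\le C(d^3+\alpha),\qquad\cE\le C(\delta d^2+d^4+\alpha),\qquad d\le2\beta+C\sqrt\alpha .
\]
\end{lemma}

\begin{proof}
The identity $\int(r^2-1)\tau\,ds=0$ reads
\[
2\ell\bar b=-\int\zeta^2ds+\int(2\zeta+\zeta^2)x\,ds .
\]
With \eqref{eq:T}, this gives the first estimate, and also $|\bar b|\le C(d^2+\alpha)$.

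Next, \eqref{eq:area} and \eqref{eq:curv} yield
\[
2\cA\ge\int\Big(\zeta_s^2-\zeta^2+\zeta\zeta_s^2+\frac{x^2}2\Big)ds .
\]
The nonzero frequencies of $b$ are at least $2\nu\ge3/2$ in absolute value. Thus
\[
\int(\zeta_s^2-\zeta^2)\,ds\ge c\|b\|_{H^1}^2-C\bar b^2-C(1-\nu^2)d^2 .
\]
Since $\int ww_s^2\,ds=0$,
\[
\Big|\int\zeta\zeta_s^2ds\Big|=\Big|\int\big(bw_s^2+\zeta(2w_sb_s+b_s^2)\big)ds\Big|\le C\big(d^2\|b\|_{H^1}+d\|b\|_{H^1}^2\big).
\]
The bound on $\cE$ follows from Young's inequality and \eqref{eq:T}. Finally,
\[
d\le\beta+C\sqrt\cE\le\beta+C(\sqrt\delta\,d+d^2+\sqrt\alpha),
\]
which gives the last estimate if $d_1$ is small.
\end{proof}

\subsection{Expansion of $\cK$}

\begin{lemma}\label{lem:K}
Under \eqref{eq:small}, $\cK+4\cA\ge c\,d^4-C\delta d^3-C\alpha$.
\end{lemma}

\begin{proof}
Let $q=r+1/r=2+\zeta^2/r$. Using $4L=\int(3+r^2)\tau\,ds$, we find
\[
\cK+4\cA=\int(\tau-r)(q\tau-2)\,ds=\int(\zeta+x)\Big(qx-\frac{\zeta^2}r\Big)ds .
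\]
By \eqref{eq:curv}, the last integrand equals
\[
\zeta\zeta_s^2-\zeta^3+\left[(q+\zeta)x^2-\frac{1-\zeta}r\,x\zeta^2+\frac{\zeta^4}r\right].
\]
The bracket is a quadratic form in $(x,\zeta^2)$ with coefficients close to $(2,-1,1)$. It is therefore at least $\zeta^4/2$. By H\"older's inequality and Lemma \ref{lem:decomp},
\[
\int\zeta^4ds\ge c\beta^4\ge c\,d^4-C\alpha .
\]

We expand the cubic term in powers of $b$. The part independent of $b$ has zero integral. We integrate the linear part by parts, using $w_{ss}=-\nu^2w$ and $w_s^2=\nu^2(\beta^2-w^2)$. This gives
\[
\int(\zeta\zeta_s^2-\zeta^3)\,ds=-\ell\nu^2\beta^2\,\bar b-3(1-\nu^2)\int bw^2ds+O(d\,\cE).
\]
By Lemma \ref{lem:decomp} and \eqref{eq:T}, the right hand side is at least $-C(d^5+\delta d^3+\alpha)$. The term $Cd^5$ is absorbed by $c\,d^4$ if $d_1$ is small.
\end{proof}

\subsection{Expansion of the force}\label{subsect:force}

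\begin{lemma}\label{lem:force}
Under \eqref{eq:small}, with $\omega$ given by \eqref{eq:omega},
\begin{gather}
|N|\le Cd,\qquad d\le C(|N|+\sqrt\alpha),\label{eq:Nd}\\
|\cF-\omega^2N|\le C\big(\sqrt\delta\,d^2+d^3+d\sqrt\alpha+\alpha\big).\label{eq:force}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:green} and the definition of $n$,
\begin{align*}
N&=\frac1k\int e^{ikz}\,rI_1(kr)\,\tau\,ds,\\
\cF&=k^2\int e^{ikz}\,r\big[I_1'(kr)\tau^2-2iI_1(kr)\tau\zeta_s-I_0(kr)\zeta_s^2\big]ds .
\end{align*}
Set $Z=\int e^{ikz}\zeta\tau\,ds$. We have $\int e^{ikz}\tau\,ds=0$ and $\int e^{ikz}\zeta_s\,ds=-ikZ$. We also use the Bessel identities
\[
\big(rI_1(kr)\big)_r=krI_0(kr),\qquad I_1'(k)+kI_1''(k)=(k+k^{-1})I_1(k).
\]
Taylor's formula in $\zeta$ and the relation $2x=\zeta_s^2+x^2$ then give
\[
N=I_0(k)Z+\mathcal R_1,\qquad\cF=k(1-k^2)I_1(k)Z+\mathcal R_2 .
\]
Here $|\mathcal R_1|\le Cd^2$, and both remainders have the form
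\begin{equation}\label{eq:rem}
\int e^{ikz}\Big[Q(\zeta,\zeta_s)+O\big(|\zeta|^3+|\zeta|x+|\zeta_s|x+x^2\big)\Big]ds,
\end{equation}
where $Q$ is a quadratic form with bounded constant coefficients.

Since $z(s)=z(0)+s+O(\cT)$ and $k-\nu=O(\cT)$, we have
\begin{equation}\label{eq:phase}
e^{ikz(s)}=e^{ikz(0)}e^{i\nu s}+O(\cT).
\end{equation}
Hence $|Z|=\ell\beta/2+O(d\,\cT)$, and \eqref{eq:Nd} follows from Lemma \ref{lem:decomp}.

The linear terms cancel in $\cF-\omega^2N$, so it remains to estimate \eqref{eq:rem}. By the Cauchy-Schwarz inequality, $\int|\zeta_s|x\,ds\le Cd\,\cT+\cE$. The $O$-terms thus contribute at most $C(d^3+d\,\cT+\cE)$. The function $Q(w,w_s)$ contains only the frequencies $0$ and $\pm2\nu$, so it is orthogonal to $e^{\pm i\nu s}$. Using \eqref{eq:phase} and $\int\zeta_s^2ds\le2\cT$, we obtain
\[
\Big|\int e^{ikz}Q(\zeta,\zeta_s)\,ds\Big|\le C\big(d\sqrt\cE+\cE+\cT(d^2+\cT)\big).
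\]
Now \eqref{eq:force} follows from \eqref{eq:T} and Lemma \ref{lem:decomp}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:corr}}

The constant $d_1$ is now fixed, and we take $\delta_0\le d_1$.

Suppose first that $d\le d_1$. Since $\omega^2\ge c\delta$, Lemma \ref{lem:force} and Young's inequality give
\[
\Real(\overline N\cF)\ge c\delta d^2-C\big(\sqrt\delta\,d^3+d^4+d^2\sqrt\alpha+\alpha\big)\ge c_2\delta d^2-C(d^4+\alpha).
\]
Adding Lemma \ref{lem:K}, we obtain, for $\gamma\le1$,
\[
\cK+4\cA+\gamma\Real(\overline N\cF)\ge(c_1-C\gamma)d^4-C\delta d^3+c_2\gamma\delta d^2-C\alpha .
\]
Take $\gamma$ so small that $C\gamma\le c_1/2$, and write $C\delta d^3\le\frac{c_1}2d^4+C'\delta^2d^2$. If $C'\delta_0\le c_2\gamma/2$, we obtain \eqref{eq:corr}.

Suppose now that $d\ge d_1$. By \eqref{eq:osc}, the quantities $d$, $|N|$ and $|\cF|$ are bounded by a universal constant. Proposition \ref{prop:geom} gives
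\[
\cK+\gamma\Real(\overline N\cF)\ge c\,d_1^4-C\delta-C\gamma+6\cA_--C\cA_+ .
\]
This implies \eqref{eq:corr} when $\gamma$ and $\delta_0$ are small. \qed

\section{Breakdown of solutions}\label{Sect:proof}

We now combine the virial identities with the geometric estimates. In each theorem it suffices to prove the integral bound on $\nk^2$. Indeed, $a\le L+\en$ by \eqref{eq:en}, so Lemma \ref{lem:cheeger} bounds $\nk$ from below along solutions of \eqref{eq:WW}.

\subsection{Arbitrary periods}

\begin{proof}[Proof of Theorem \ref{thm:all}]
By the Cauchy-Schwarz inequality,
\[
L^2=\Big(\int\tau\,ds\Big)^2\le a\int\frac{\tau^2}r\,ds .
\]
Hence $\cK\ge L^2/a-2a$. As $a\le E/2\pi<L/\sqrt2$, the quantity $\cK$ is bounded from below by a positive constant. Propositions \ref{prop:virial} and \ref{prop:reverse} then give $\cV'\ge c\,\nk^2(\cV^2+1)$. Integrating $(\arctan\cV)'\ge c\,\nk^2$, we find $\int_J\nk^2dt\le\pi/c$.
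\end{proof}

\subsection{The modified virial quantity}

Define
\[
\tV:=\cV\quad\text{if }L\le2\pi,\qquad\tV:=\cV+\gamma\Real(\overline NN')\quad\text{if }L>2\pi .
\]

\begin{lemma}\label{lem:mod}
There are universal constants $\gamma,\delta_0>0$ with the following property. Let $L<\Lambda:=2\pi+\delta_0$ and $\en\le\delta_0$. Then $\nk|\tV|\le C\sqrt\cD$. Moreover,
\begin{align}
\tV'&\ge\tfrac12\cD+c\,d^4+4|\en|&&\text{if }\en\le0,\label{eq:neg}\\
\tV'&\ge\tfrac12\cD+c\,d^2-C\en_+&&\text{if }L>2\pi.\label{eq:pos}
\end{align}
The constants $c,C$ depend only on $L$, and are uniform for $L$ in compact subsets of $]2\pi,\Lambda[$.
\end{lemma}

\begin{proof}
Recall that $\cA\le\en$. For $L\le2\pi$, the lemma follows from Propositions \ref{prop:virial}, \ref{prop:reverse} and \ref{prop:geom}.

Let $L>2\pi$. By \eqref{eq:osc}, \eqref{eq:D} and \eqref{eq:mode},
\begin{equation}\label{eq:Nbounds}
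|N|\le C,\qquad|N'|^2\le C\cD,\qquad|N''-\cF|\le C\iint r|u|^2\le C\cD,
\end{equation}
with universal constants. The bound on $\tV$ follows from Proposition \ref{prop:reverse}. Furthermore,
\[
\tV'=\cD+\cK+\gamma|N'|^2+\gamma\Real(\overline NN'')\ge(1-C\gamma)\cD+\cK+\gamma\Real(\overline N\cF).
\]
Fix $\gamma$ so small that $C\gamma\le1/2$ and Proposition \ref{prop:corr} applies, and let $\delta_0$ be given by that proposition. Then \eqref{eq:corr} yields \eqref{eq:pos}. It also yields \eqref{eq:neg}, because $d$ is bounded and $\cA_-\ge|\en|$ when $\en\le0$.
\end{proof}

\subsection{The energy threshold}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\en<0$, Lemma \ref{lem:mod} gives
\[
\tV'\ge c\,\nk^2\big(\tV^2+|\en|\big).
\]
Integrating the derivative of $\arctan(\tV/\sqrt{|\en|})$, we obtain $\int_J\nk^2dt\le\pi/(c\sqrt{|\en|})$. This is \eqref{eq:main}.

Now let $\en=0$, and consider a solution of \eqref{eq:WW} defined on $\R$. As $\nk$ is bounded from below, $\tV'\ge c\tV^2$ on $\R$. If $\tV(t_0)\ne0$ for some $t_0$, this inequality forces $\tV$ to become infinite in finite time, in the future or in the past. Hence $\tV\equiv0$. Then \eqref{eq:neg} gives $\cD=d=0$, and the solution is the cylinder at rest.
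\end{proof}

\subsection{Small perturbations}

\begin{proof}[Proof of Theorem \ref{thm:small}]
The mean radius of the data is $R+O(\epsilon)$. Normalizing it to $1$ changes $L$, $\omega$ and $\cU$ by $O(\epsilon)$, and changes $t_\epsilon$ by $o(1)$. All the constants below are uniform for $L$ in compact subsets of $]2\pi,\Lambda[$. We may thus assume that the mean radius is exactly $1$.

Consider a regular solution on $[0,T[$, with $t_\epsilon<T\le1/\epsilon$. We first follow the unstable mode until it reaches a fixed size, and then use the Riccati inequality.

\smallskip
\noindent\emph{Step 1: the initial data.}
By \eqref{eq:area} and Dirichlet's principle,
\[
d(0)\le C\epsilon,\qquad|\en|\le C\epsilon^2,\qquad|\tV(0)|\le C\epsilon^2 .
\]
Let $Y_\pm=N'\pm\omega N$. Since $W$ is harmonic, $N'=\int r\phi\,\partial_nW\,ds$. Hence
\begin{align*}
N(0)&=\epsilon I_0(k)\int\eta_1e^{ikz}dz+O(\epsilon^2),\\
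N'(0)&=\epsilon kI_1(k)\int\psi_1e^{ikz}dz+O(\epsilon^2).
\end{align*}
In particular, $Y_+(0)=\epsilon I_0(k)\,\cU+O(\epsilon^2)$. For small $\epsilon$, we therefore have $|Y_\pm(0)|\le C_0\epsilon$ and $|Y_+(0)|\ge c_0\epsilon$.

\smallskip
\noindent\emph{Step 2: growth of the unstable mode.}
As long as $d\le d_1$, the estimates of Section \ref{Sect:local} hold with $\alpha\le C\epsilon^2$. By \eqref{eq:en} and \eqref{eq:area},
\[
\iint r|u|^2=2(\en-\cA)\le C(\epsilon^2+d^2).
\]
Combining this with \eqref{eq:Nbounds} and Lemma \ref{lem:force}, we obtain
\begin{equation}\label{eq:ode}
d^2+|Y_\pm'\mp\omega Y_\pm|\le C\big(|N|^2+\epsilon^2\big).
\end{equation}
Let $\rho\in\,]0,1[$ be a small constant independent of $\epsilon$, and define $t_1<t_\epsilon$ by $\epsilon e^{\omega t_1}=\rho$. Suppose that
\[
d\le d_1,\qquad|Y_\pm(t)|\le2C_0\epsilon e^{\omega t}
\]
on some interval $[0,t_*]\subset[0,t_1]$. On this interval, \eqref{eq:ode} and Duhamel's formula give
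\[
d\le C\rho,\qquad|Y_\pm(t)-e^{\pm\omega t}Y_\pm(0)|\le C\epsilon^2e^{2\omega t}\le C\rho\,\epsilon e^{\omega t}.
\]
For small $\rho$, both assumptions are strictly improved. By continuity they hold on $[0,t_1]$, and there $|Y_+(t)|\ge\frac{c_0}2\epsilon e^{\omega t}$.

By \eqref{eq:Nd} and \eqref{eq:Nbounds}, $|Y_+|^2\le C(\cD+d^2)$. Thus \eqref{eq:pos} gives $\tV'\ge c|Y_+|^2-C\epsilon^2$ on $[0,t_1]$. After integration,
\[
\tV(t_1)\ge c\rho^2-C\epsilon^2(1+t_1)\ge v_0
\]
for small $\epsilon$, where $v_0>0$ does not depend on $\epsilon$.

\smallskip
\noindent\emph{Step 3: the Riccati inequality.}
Lemma \ref{lem:mod} requires no closeness to the cylinder. On the whole of $[t_1,T[$ it gives $\tV'\ge c\,\nk^2\tV^2-C_1\epsilon^2$. The function
\[
X(t)=\tV(t)+C_1\epsilon^2(t-t_1)
\]
is therefore nondecreasing, and $X\ge v_0$. Since $T\le1/\epsilon$, we have $\tV\ge X-C_1\epsilon\ge X/2$ for small $\epsilon$. Hence $X'\ge\frac c4\nk^2X^2$, and
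\[
\int_{t_1}^T\nk^2dt\le\frac4{c\,v_0}.
\]

For the solution of \eqref{eq:WW}, either $T_+\le t_\epsilon$, or we may take $T=\min(T_+,1/\epsilon)$. In the second case $\nk\ge1/8$ gives $T\le t_\epsilon+C$. For small $\epsilon$, this means that $T_+\le t_\epsilon+C$.
\end{proof}

\appendix

\section{Proof of the pointwise inequality}\label{App}

We prove Lemma \ref{lem:point}. At $F=\rho$, the left hand side of \eqref{eq:point} equals
\[
H(\rho):=-\frac{(\rho-1)^2(2\rho-1)}\rho .
\]

\subsection{The case $\rho<2/3$}

Here $\Theta'=0$, and \eqref{eq:Theta} gives
\[
2\Theta\mu-\mu^2\ge(1-m)(m+0.04).
\]
Since $1-m\ge\mu^4$, it suffices to show that the left hand side of \eqref{eq:point} is at least $-\frac14m(1-m)$.

If $m\le1/3$, the left hand side is at least
\[
4\sqrt{1+m}-4-2m\ge-\frac{m^2}2\ge-\frac14m(1-m).
\]
If $m\ge1/3$, it is increasing in $F\ge\rho$, and so is at least $H(\rho)$. Now
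\[
H(\rho)+\frac{m(1-m)}4=\frac{1-\rho}{4\rho}\big(\rho^4+\rho^3+8\rho^2-12\rho+4\big).
\]
The last polynomial can be written as
\[
\Big(\rho^2+\frac\rho2-\frac23\Big)^2+\Big(\frac{109}{12}\rho^2-\frac{34}3\rho+\frac{32}9\Big).
\]
It is positive, because the quadratic has discriminant $-20/27$.

\subsection{The case $2/3\le\rho\le12/5$}

Set
\[
g=\Theta'(\rho)=4-\frac2\rho,\qquad q=\rho+\frac1\rho,\qquad U=\frac{y^2}4\le\frac65 .
\]

\smallskip
\noindent\emph{Step 1: two inequalities for $g$.}
We claim that
\begin{equation}\label{eq:g}
\frac{g^2}2\le4\rho-q,\qquad\frac32g^2+U\le8\rho .
\end{equation}
The first follows from the identity
\[
2(4\rho-q)-g^2=\frac{2(\rho-1)^2(3\rho-2)}{\rho^2}.
\]
For the second, we compute
\[
\frac{5\rho^2}2\Big(8\rho-\frac32g^2-\frac65\Big)=20\rho^3-63\rho^2+60\rho-15=(\rho-1.4)^2(20\rho-7)+1.2\rho-1.28 .
\]
This is clearly positive for $\rho\ge1.1$. For $2/3\le\rho\le1.1$, it is at least $0.09\cdot6-0.48>0$.

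\smallskip
\noindent\emph{Step 2: dependence on $F$.}
Write $F=\rho/\tau$ with $0<\tau\le1$, and let $x=1-\tau$. We claim that
\begin{equation}\label{eq:slope}
4F+\frac{1+m}F-4-2m\ge H(\rho)+\frac14\left(2yg\frac{\sqrt{F^2-m}}\rho-y^2\right).
\end{equation}
After multiplication by $\tau$, this is equivalent to
\begin{equation}\label{eq:slope2}
x(4\rho-q\tau)+U\tau\ge g\sqrt{Ux(1+\tau)} .
\end{equation}

Suppose that $4q\tau\ge g^2$. By \eqref{eq:g}, $4\rho-q\tau\ge g^2/2+qx$. Hence
\[
4\tau(4\rho-q\tau)\ge2\tau g^2+xg^2=(1+\tau)g^2 ,
\]
and \eqref{eq:slope2} follows from the inequality of arithmetic and geometric means.

Suppose instead that $4q\tau<g^2$. By \eqref{eq:g},
\[
4\rho-q\tau\ge4\rho-\frac{g^2}4\ge\frac{g^2+U}2 .
\]
The left hand side of \eqref{eq:slope2} is then at least $\frac12\big(xg^2+U(1+\tau)\big)$, and we conclude in the same way.

\smallskip
\noindent\emph{Step 3: dependence on $\rho$.}
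In view of \eqref{eq:slope}, it remains to prove that
\[
H+\frac14(2\Theta\mu-\mu^2)\ge c\mu^4 .
\]
The left hand side equals $\frac\mu2\Xi(\rho)$, where
\[
\Xi(\rho)=\Theta(\rho)-\frac{\rho^2-1}2-\frac{2(\rho-1)(2\rho-1)}{\rho(\rho+1)} .
\]
We have $\Xi(1)=0$, and differentiation gives
\[
\Xi'(\rho)=4-\frac2\rho-\rho-\frac{2(5\rho^2-2\rho-1)}{\rho^2(\rho+1)^2}=\frac{(\rho-1)^2(2+6\rho-\rho^3)}{\rho^2(\rho+1)^2}.
\]
On $[2/3,12/5]$ we have $2+6\rho-\rho^3>2$. Thus $\Xi'\ge c(\rho-1)^2$, and $\mu\,\Xi\ge c\mu^4$. This completes the proof. \qed

\end{document}
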